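\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmL}{Theorem \textnormal{(Laghi and Lyall \cite{LL}, Choi \cite{Choi})}}
\newtheorem*{thmP}{Theorem \textnormal{(Lion and Rolin \cite{LR}; see also \cite[\S2]{CM})}}
\newcommand{\R}{\mathbf R}
\newcommand{\kk}{\mathbf k}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\hX}{\widehat X}

\begin{document}
\title[Strongly singular integrals and rational decay exponents]{Strongly singular integrals on homogeneous groups and the rationality of $L^2$ decay exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal $L^2$ decay exponent of an oscillatory integral operator with real-analytic phase is rational, in every dimension and with no hypothesis on the mixed Hessian. It follows that, for every real-analytic quasi-norm on every homogeneous group, the critical order of the associated strongly singular integral is a rational multiple of the exponent in its phase. Both results come from a testing theorem for subanalytic kernels of variable sign.
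\end{abstract}
\maketitle
\setlength{\parskip}{4pt}

\section{Introduction}

A homogeneous group is $\R^d$ with a nilpotent group law, written in exponential coordinates, for which the dilations $x\mapsto(\delta^{q_1}x_1,\dots,\delta^{q_d}x_d)$, with $q_j>0$, are automorphisms. Its homogeneous dimension is $Q=\sum q_j$. A quasi-norm is a continuous function $\rho$ that is homogeneous of degree one and positive away from the origin. We study the strongly singular operators
\[T_{\alpha,\beta}f=f*K_{\alpha,\beta},\qquad K_{\alpha,\beta}=\rho^{-Q-\alpha}e^{i\rho^{-\beta}}\chi(\rho).\]
Here $\beta>0$, the cutoff $\chi\in C_0^\infty(\R)$ equals $1$ near $0$, and $K_{\alpha,\beta}$ is understood as the sum of its smooth dyadic pieces.

The Euclidean theory goes back to Hirschman, Wainger and Fefferman; see \cite{F}. On the Heisenberg group these operators were first considered by Lyall \cite{L}. There the answer depends on the quasi-norm, and it changes even within the Kor\'anyi family.

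\begin{thmL}
Let $\rho(x,t)=(|x|^4+t^2)^{1/4}$ on the Heisenberg group $\mathbf H^n_a$ with structure constant $a\neq0$. There is a constant $C_\beta$ such that $T_{\alpha,\beta}$ is bounded on $L^2$ if and only if $\alpha\le\gamma\beta$, where $\gamma$ is $n+\frac12$, $n+\frac14$ or $n+\frac13$ according as $a^2<C_\beta$, $a^2=C_\beta$ or $a^2>C_\beta$.
\end{thmL}

The proofs compute a mixed Hessian and identify its singularities. For a general quasi-norm there is no classification of these singularities, and it is not evident what kind of number the critical order is. Our first result answers this question.

\begin{thm}\label{A}
Let $\rho$ be a quasi-norm on a homogeneous group that is real-analytic away from the origin, and let $\beta>0$. There is a rational number $\gamma\in[\frac12,\frac d2]$ such that $T_{\alpha,\beta}$ is bounded on $L^2$ if $\alpha<\gamma\beta$ and unbounded if $\alpha>\gamma\beta$.
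\end{thm}

This follows from our main theorem, which concerns the operators
\[T_\lambda f(x)=\int e^{i\lambda\Phi(x,y)}\Psi(x,y)f(y)\,dy,\qquad\Psi\in C_0^\infty(\R^{d_1}\times\R^{d_2}).\]

\begin{thm}\label{B}
Let $\Phi$ be real-valued and real-analytic near a point $z$. There is a rational number $\gamma=\gamma(\Phi,z)$ with the following properties.
\begin{itemize}
\item[(i)] For each $\e>0$ we have $\|T_\lambda\|_{L^2\to L^2}=O(\lambda^{-\gamma+\e})$ as $\lambda\to\infty$, whenever $\Psi$ is supported in a sufficiently small neighborhood of $z$.
\item[(ii)] If $\Psi(z)\ne0$, then $\limsup_{\lambda\to\infty}\lambda^\gamma\|T_\lambda\|_{L^2\to L^2}>0$.
\end{itemize}
\end{thm}

For scalar oscillatory integrals, rationality is a classical consequence of resolution of singularities; see \cite{M}. That argument does not apply to operators, because only changes of variable that keep $x$ and $y$ separate respect the norm. H\"ormander \cite{H} treated non-degenerate phases, and Phong and Stein \cite{PS} expressed $\gamma$ through a Newton polygon when $d_1=d_2=1$. In higher dimensions the literature gives the exponent for particular classes. These include folds and related singularities \cite{GS}, homogeneous polynomials under genericity assumptions \cite{T,GPT}, and special phases in $2+1$ variables \cite{CLY,LT,X}.

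The underlying fact does not involve oscillation. By subanalytic we always mean globally subanalytic. A function is \emph{constructible} if it is a real polynomial in positive subanalytic functions and their logarithms. We write $\|K\|$ for the $L^2$ norm of the operator with kernel $K$.

\begin{thm}\label{C}
Let $K_\tau(x,y)$ be a bounded constructible function of $(\tau,x,y)\in(0,1)\times[0,1]^n\times[0,1]^n$. Either $\|K_\tau\|=0$ for all small $\tau$, or there is a rational $\gamma$ such that
\[c\,\tau^\gamma\le\|K_\tau\|\le C_\e\tau^{\gamma-\e}\]
for all small $\tau$ and all $\e>0$.
\end{thm}

We use o-minimal geometry \cite{vdD,YC} and the following theorem of Cluckers and Miller \cite{CM}: if $f(x,y)$ is constructible and is integrable in $y$ for every $x$, then $\int f(x,y)\,dy$ is constructible. These tools were applied to scalar oscillatory integrals in \cite{BGZZ}. The growth argument of Section \ref{tight} is in the spirit of Christ's method of refinements \cite{Chr}. The propagation argument of Section \ref{rank} is modeled on the algebraicity theorems of Webster \cite{W} and of Baouendi, Ebenfelt and Rothschild \cite{BER}.

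\section{Reduction to a testing estimate}\label{red}

A \emph{chart} is an injective subanalytic map $(0,1)^n\to[0,1]^n$ whose Jacobian has modulus between $J$ and $2^nJ$, for some $J>0$, wherever the map is $C^1$. All three theorems reduce to the following one.

\begin{thm}\label{key}
Let $K_c(x,y)$ be a constructible family of kernels on $[0,1]^n\times[0,1]^n$ with $|K_c|\le1$, and suppose that $0<\|K_{c_i}\|\to0$. Then, along a subsequence, there are charts belonging to a single subanalytic family whose images $X_i$ satisfy
\[\|K_{c_i}\one_{X_i}\|_2\ge\|K_{c_i}\|^{1+o(1)}|X_i|^{1/2}.\]
\end{thm}

The essential point is that the complexity of $X_i$ stays bounded while the loss in the exponent tends to zero.

\begin{propn}\label{rat}
Let $K_{\tau,r}$, $0<\tau,r<1$, be a constructible family of kernels on $[0,1]^n\times[0,1]^n$, bounded by $1$, with $\|K_{\tau,r}\|$ nondecreasing in $r$. Let $\gamma$ be the supremum of those $\delta$ for which $\|K_{\tau,r}\|=O(\tau^\delta)$ for some $r$. If $0<\gamma<\infty$, then $\gamma$ is rational, and for each $r$ we have $\|K_{\tau,r}\|\ge c_r\tau^\gamma$ for small $\tau$.
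\end{propn}

\begin{proof}
Choose $\tau_i,r_i\to0$ with $\|K_{\tau_i,r_i}\|=\tau_i^{\gamma+o(1)}$. Let $X_b$ run through the images of the charts in the family given by Theorem \ref{key}. The function
\[H(\tau,r,b,J)=J^{-1}\|K_{\tau,r}\one_{X_b}\|_2^2\le2^n\|K_{\tau,r}\|^2\]
is constructible, and $H=\tau^{2\gamma+o(1)}$ along a sequence. Write $H$ as a polynomial in positive subanalytic functions $g_1=\tau$, $g_2=r$, $g_3,\dots,g_k$ and their logarithms.

By uniformization and resolution \cite{BM}, the closure of the range of $(g_j)$ in $(\mathbf P^1)^k$ is the image of a compact analytic manifold on which each $g_j$ is locally a Laurent monomial times a unit. (We discard components on which some $g_j$ is identically $0$ or $\infty$.) A subsequence of our sequence lifts to a sequence tending to the origin of a coordinate orthant $y_i\ge0$. There $r(0)=0$, $\tau\approx y^\nu$, and
\[H=\sum_{I}F_{I}(y)(\log y)^{I},\]
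where each $F_I$ is a Laurent monomial times an analytic function.

Let $m_i$ be the least order of the $F_I$ along $y_i=0$. Monomials in the logarithms are linearly independent over analytic germs. So if the other variables are fixed at generic small values, then $H\sim Cy_i^{m_i}|\log y_i|^{k_i}$ as $y_i\to0$, with $C\ne0$. Hence $m_i\ge2\gamma\nu_i$. If $\nu_i=0$, the boundedness of $H$ gives $m_i>0$ or $m_i=k_i=0$. Therefore $H\le C\tau^{2\gamma'}|\log\tau|^C$ near the origin, where $2\gamma'=\min_{\nu_i>0}m_i/\nu_i\ge2\gamma$. Our sequence forces $\gamma'=\gamma$.

Let $y_i\to0$ for an index attaining the minimum. We find values $\tau\to0$ at which $H\ge c\tau^{2\gamma}$, with $r$ as small as we please. The set of such $\tau$ is definable in the o-minimal structure $\R_{\rm an,exp}$, so it contains an interval $(0,\tau_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The trace of $(K_\tau^*K_\tau)^2$ is constructible in $\tau$, so for small $\tau$ it vanishes or exceeds a power of $\tau$. In the second case apply Proposition \ref{rat} to $\tau K_\tau/\sup|K|$.
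\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Adding dummy variables, assume $d_1=d_2=d$. Let $N_r(\lambda)$ be the norm of the kernel $e^{i\lambda\Phi}$ restricted to the cube of side $r$ about $z$. Expanding smooth functions in Fourier series shows that $\|T_\lambda\|\le CN_r(\lambda)$ if $\Psi$ is supported in this cube, and that $N_r(\lambda)\le C\|T_\lambda\|$ if $\Psi$ has no zero on its closure. Testing on a ball of radius $c/\lambda$ gives $N_r(\lambda)\ge c_r\lambda^{-d/2}$.

Let $w$ be a nonzero step function on $[0,1]$ with $|w|\le1$ and $d$ vanishing moments. By Plancherel's theorem in $s$, the kernel
\[w\bigl((\Phi(x,y)-s+s')/\tau\bigr),\qquad(x,y)\text{ in the cube},\quad s,s'\in\R,\]
has norm $\tau\sup_\lambda|\widehat w(\tau\lambda)|N_r(|\lambda|)$. For $0\le\delta<d$ this is $O(\tau^{1+\delta})$ if and only if $N_r(\lambda)=O(\lambda^{-\delta})$, and likewise with $o$ in place of $O$. Since $s-s'$ is bounded on the support, restricting to $0\le s'\le1$ changes the norm by a bounded factor. Now rescale and apply Proposition \ref{rat}.
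\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\Phi(x,y)=\rho(y^{-1}x)^{-\beta}$. The exponent $\gamma(\Phi,\cdot)$ is lower semicontinuous and is invariant under left translations and dilations. It therefore attains a minimum $\gamma\le d/2$ off the diagonal. At any $x\neq0$ one of the functions $\partial_{y_k}\Phi(\cdot,0)$ is nonzero. Being homogeneous of negative degree, it has nonzero gradient there. Thus $\Phi_{xy}\ne0$, and the one-dimensional case of \cite{H} gives $\gamma\ge\frac12$.

After rescaling, the $j$th dyadic piece of $T_{\alpha,\beta}$ has kernel $2^{j\alpha}\Psi_0(y^{-1}x)e^{i2^{j\beta}\Phi}$, with $\Psi_0$ supported in an annulus. This operator is local and left-invariant, so a partition of unity bounds its norm by $C2^{j(\alpha-\gamma\beta+\e)}$. These bounds are summable if $\alpha<\gamma\beta$. Conversely, suppose $T_{\alpha,\beta}$ is bounded. Rescaling it and cutting off near a minimizing point gives $\lambda^{\alpha/\beta}\|T_\lambda\|\le C$. Hence $\alpha\le\gamma\beta$.
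\end{proof}

\section{Tame sets and a theorem of Lion and Rolin}

\begin{thmP}
Given finitely many subanalytic functions $G(z,y)$, $y\in\R$, there is a finite partition into subanalytic graphs and bands over the $z$-space such that on each band
\begin{equation}\label{prep}
G=B_0(z)|y-c(z)|^{p_0}\,U\bigl(B_1(z)|y-c(z)|^{p_1},\dots,B_k(z)|y-c(z)|^{p_k}\bigr).
\end{equation}
Here $c$ and the $B_j$ are subanalytic, $y\ne c(z)$, and the $p_j$ are rational. The arguments of $U$ are bounded, and $U$ is analytic and nonzero near the closure of their range.
\end{thmP}

We call the walls of the bands and the centers $c(z)$ the \emph{exceptional points}. If $\Delta$ is the distance from $y$ to them, then
\begin{equation}\label{logder}
|\partial_yG|\le C|G|/\Delta.
\end{equation}

\begin{lem}\label{bern}
For constructible $M(z,y)$ there are finitely many subanalytic functions $c_i(z)$ such that, if $0<\Delta\le\min|y-c_i(z)|$, then for every $j$
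\[|\partial_y^jM(z,y)|\le C_j\Delta^{-j}\sup|M(z,\cdot)|.\]
\end{lem}

\begin{proof}
Prepare the functions occurring in $M$ and let the $c_i$ be the exceptional points. For $|s|\le s_0$ we get $M(z,y+\Delta s)=\sum_iA_iU_i(b,s)$. Here $A_i$ and $b$ do not depend on $s$, the point $(b,s)$ stays in a fixed compact set, and the $U_i$ are analytic near that set. The vectors $(\partial_s^jU_i)_i$ generate an increasing chain of coherent sheaves, which is stationary on the compact set. Hence, for some $j_0$, we have $|\partial_s^jM|\le C_j\sum_{j'\le j_0}|\partial_s^{j'}M|$ for all $j$. The case $j=j_0+1$ and interpolation bound the right side by $C\sup|M|$.
\end{proof}

\subsection{Conventions}
The proof of Theorem \ref{key} takes several successive limits, and we use nonstandard language to organize them. Fix a countable collection of subanalytic functions containing the field operations, $\log|_{[1,2]}$, and the functions occurring in $K_c$. Enlarge it, keeping it countable, so that it is closed under first-order definitions and contains all functions produced from its members by preparation and integration. Enumerate the formulas of this language.

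Work in a polysaturated extension ${}^*\R$. Fix an infinite index $i$, let $T$ be the operator with kernel $K_{c_i}$, and put $t=\|T\|$, a positive infinitesimal. The letters $\e,\delta$ denote standard positive numbers. Write
\[x\preceq y\ \text{ if }|x|\le t^{-\e}|y|\text{ for all }\e,\qquad x\prec y\ \text{ if }|x|\le t^{\delta}|y|\text{ for some }\delta,\]
and $x\asymp y$ if $x\preceq y\preceq x$. By saturation, if an internal function is $\preceq1$, or $\prec1$, at each point of an internal set, then so is its supremum.

A set or map is \emph{definable} if it is given by a standard formula with parameters in ${}^*\R$. An integer $D\in{}^*\mathbf N$ is \emph{tame} if $\Theta(D)\le1/t$ for every standard $\Theta:\mathbf N\to\mathbf N$. A set or map is \emph{tame} if it is given, with parameters, by a formula whose number is tame. Tame constructible functions are defined in the same way. Thus definable means bounded complexity, and tame means complexity growing very slowly. Standard operations preserve tameness, and any constant depending only on a tame formula is at most $\log\log(1/t)$.

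Tameness is a conjunction of internal conditions, so saturation applies to tame objects: \emph{if each finite subset of a countable list of internal conditions is satisfied by a tame object, then so is the whole list.}

A cube is \emph{large} if its side is $\asymp1$. A function on a large cube is \emph{regular} if all its derivatives of standard order exist and are $\preceq1$. A \emph{regular submersion} also has a maximal Jacobian minor $\asymp1$. The inverse function theorem and the existence theorem for flows lose only powers of the constants involved, so they hold for regular maps on smaller large cubes. By interpolation, a regular function that is $\prec1$ has all derivatives $\prec1$.

A point of $[0,1]^k$ is \emph{generic} over countably many internal objects if it lies in no tame set of measure $\prec1$ obtained from them and $t$ by a standard construction. By saturation every large cube contains generic points.

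\begin{lem}\label{tame}
In the following, sets and domains lie in unit cubes and $C$ is standard.
\begin{itemize}
\item[(i)] A tame set of dimension $k$ is covered by $s^{-k}\log\log(1/t)$ cubes of side $s\le1$. In particular the $s$-neighborhood of the boundary of a tame set has measure $\preceq s$, a tame set of measure $\succeq1$ contains a large cube, and genericity survives perturbations $\prec1$.
\item[(ii)] Up to measure $t^C$, a tame set is the disjoint union of the images of $\preceq1$ tame charts. For a definable family of sets, the charts depend definably on the parameter and on a label from a fixed set of size $\preceq1$.
\item[(iii)] Let $G$ be tame and $z$ generic over $G$. On a large cube about $z$, either $G=0$, or $G/G(z)$ is regular with values in $[\frac12,2]$. One cube serves for countably many $G$.
\item[(iv)] If $G$ is a tame map and both $z$ and $G(z)$ are generic over $G$, then $G$ is a regular submersion near $z$.
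\item[(v)] If $z$ is generic and $(z,y)$ is not, where $y\in[0,1]$, then $y-G(z)\prec1$ for one of a tame number of tame functions $G$ constructed from the data.
\item[(vi)] Up to measure $t^C$, a superlevel set of a tame constructible function $h$ is a disjoint union of $\preceq1$ tame sets. If $h=h_0\circ G$, with $G$ tame and $h_0$ of standard complexity, these are preimages under $G$ of definable subsets of the superlevel set of $h_0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) This is the usual entropy bound \cite{YC}.

(ii) Decompose into bands in the last variable, and discard the parts of height below $t^{C+1}$. Split each base according to the dyadic size of the height. Parametrize the bases by induction and interpolate linearly between the walls.

(iii) By \eqref{logder}, the set where $G$ is not $C^1$ or $|\nabla G|>|G|/s$ has measure $\preceq s$. By (i), so does its $s$-neighborhood. For $s=t^\e$ this neighborhood misses $z$. Apply this to all derivatives of $G$ and use saturation.

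(iv) Otherwise $z$ lies in the set $Y$ where all maximal minors are at most $t^\delta$. A tame right inverse $G(Y)\to Y$ is regular near $G(z)$, contradicting the chain rule.

(v) Let $(z,y)$ lie in a set of measure at most $t^{2\delta}$. The base points whose fibers contain an interval of length $t^\delta$ have measure at most $t^\delta$, so $z$ is not among them. Thus $y$ is within $t^\delta$ of an endpoint of a component of the fiber.

(vi) Let $\log g$ occur in $h$, and let $Y_s$ be the set of $z$ such that $g/g(z)\in[\frac12,2]$ on the $s$-ball about $z$. As in (iii), its complement has measure $\preceq s$. The set $g(Y_s)$ is a union of a tame number of intervals, and the ratio of the endpoints of each is bounded in terms of $s$ alone. The supremum of this ratio over all parameters is a subanalytic function of $s$, hence at most $s^{-D}$ with $D$ tame. So for $s=t^{C+1}$ the set $g(Y_s)$ meets at most $\log^2(1/t)$ dyadic intervals. Fixing such an interval for each $g$ gives $\preceq1$ pieces, and on each piece the logarithms are subanalytic.
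\end{proof}

Let $\kk\ni t$ be a countable definably closed subfield of ${}^*\R$. A point is \emph{free} over $\kk$ if it lies in no $\kk$-definable set of measure $\prec1$. Parts (iii)--(v) hold, with the same proofs, for free points and $\kk$-definable functions. Two points have the same \emph{type} if they lie in the same $\kk$-definable sets. By (i), the type is constant on a large cube about a free point.

\subsection{Small derivations}
Let $L\supset\kk$ be countable and definably closed. A \emph{derivation over $\kk$} is a map $\xi:L\to{}^*\R$ such that $\xi(G(z))=\nabla G(z)\cdot\xi z$ whenever $G$ is $\kk$-definable and $C^1$ near $z$. Its values on a definably independent set of generators can be prescribed freely. It is \emph{small} if $\xi x\prec x$ for all $x\in L$. Related derivations are studied in \cite{KP}. The next proof is Ingleton's Hahn--Banach argument \cite{I}.

\begin{lem}\label{ext}
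A small derivation extends to a small derivation on any larger countable definably closed field.
\end{lem}

\begin{proof}
It suffices to adjoin one element $y\notin L$. Differentiating \eqref{prep} logarithmically, we see that we need only arrange $\xi y-\xi c\prec y-c$ for all $c\in L$.

If some $c_0\in L$ satisfies $y-c_0\preceq y-c$ for all $c$, put $\xi y=\xi c_0$. Otherwise require $|\xi y-\xi c|\le|y-c|$ for all $c$. Finitely many of these conditions are met by $\xi y=\xi c$, with $c$ the nearest to $y$ among them. So all can be met. Given $c$, choose $c'$ with $y-c'\prec y-c$. Then $|\xi y-\xi c|\le|y-c'|+|\xi(c'-c)|\prec y-c$.
\end{proof}

\section{Proof of Theorem \ref{key}}

Let $A=T^*T$. Call a tame set $X$ of positive measure \emph{extremal} if $\|T\one_X\|_2\succeq t|X|^{1/2}$. Since $\|T\one_X\|_2\le|X|$, such a set has $|X|\succeq t^2$. By transfer, Theorem \ref{key} follows once we find a \emph{definable} chart with extremal image.

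\begin{lem}\label{min}
There is an extremal set whose measure $\mu$ has the following property:
\begin{equation}\label{Min}
\|T\one_X\|_2\prec t\nu^{1/2}\quad\text{whenever $X$ is tame and }|X|\le\nu\prec\mu.
\end{equation}
\end{lem}

\begin{proof}
Fix a standard $k\ge3$. The trace of $A^{2k}$ is at least $t^{4k}$. So for some $y$ the constructible functions $f_j=A^j(\cdot,y)$, which are bounded by $1$, satisfy $\|f_k\|_2\ge t^{2k}$. For some $j<k$ we then have $\|f_{j+1}\|_2\ge t^{2k/(k-1)}\|f_j\|_2$. Hence
\[\|Tf_j\|_2\ge t^{1+2/(k-1)}\|f_j\|_2,\qquad\|f_j\|_2\ge t^{2k}.\]
The layer cake formula and Lemma \ref{tame}(vi) give a tame $X$ with $\|T\one_X\|_2\succeq t^{1+2/(k-1)}|X|^{1/2}$. By saturation an extremal set exists. By saturation again, the supremum of the standard part of $\log|X|/\log t$ over extremal sets is attained. This gives \eqref{Min}.
\end{proof}

A \emph{box} is an injective tame $C^1$ map $\psi$ from a large cube into $[0,1]^n$, with Jacobian $\asymp\mu$, such that for some $f$ with $\|f\|_2\preceq\mu^{1/2}$ the function $Af$ is positive and $\succeq t^2$ on its image. We also call the image a box. It is extremal, since $\langle Af,\one_X\rangle\le t\|f\|_2\|T\one_X\|_2$. The restriction of a box to a large subcube is again a box.

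\begin{lem}\label{box}
Let $f$ and $X$ be tame, with $\|f\|_2^2\preceq\mu$, $|X|\preceq\mu$ and $\langle Af,\one_X\rangle\succeq t^2\mu$. Then $X$ contains a box on which $Af$ has constant sign and is $\succeq t^2$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality, for a suitable sign and a suitable $\eta\asymp1$ the set $\{x\in X:\pm Af\ge\eta t^2\}$ has measure $\succeq\mu$. Apply parts (vi), (ii) and (iii) of Lemma \ref{tame}.
\end{proof}

In particular boxes exist. A box is \emph{tight} if for every $\e$ it lies in a definable set of measure at most $t^{-\e}\mu$. Its \emph{rank} is the largest $m$ for which there is a definable map $a$ such that, on some large subcube, $a\circ\psi$ is a regular submersion into $[0,1]^m$. The two main steps are the following.

\begin{propn}\label{P1}
There is a tight box.
\end{propn}

\begin{propn}\label{P2}
Some tight box has rank $n$.
\end{propn}

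Tightness alone is not enough. It allows sets such as $|x_2-\sum_jt^{p_j}g_j(x_1)|<t^p$, with $p_j\uparrow p$, whose approximations have unbounded complexity. Proposition \ref{P2} removes this possibility.

Assume both propositions, and let $a$ be the map given by the second. For a suitable $\eta\asymp1$, the definable set
\[W=\{x\in[0,1]^n:\ a(x)\in[0,1]^n,\ |\det Da(x)|\ge\eta/\mu\}\]
contains a box $X$. The multiplicity of $a$ on $W$ is bounded, so $|W|\preceq\mu$. Cover $W$ up to measure $t^{10}$ by $\preceq1$ definable charts, and cut their domains into cubes of side $s$. By Lemma \ref{tame}(i), if $s\asymp1$ is small enough, then a union $X'$ of images of these cubes satisfies $\|T(\one_X-\one_{X'})\|_2\le\frac12\|T\one_X\|_2$. There are $\preceq1$ cubes, so one of the images is extremal. This proves Theorem \ref{key}.

\section{The construction of a tight box}\label{tight}

We begin with a geometric alternative. We write $U_p$ for the fiber of a set $U$ over $p$.

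\begin{lem}\label{alt}
Let $U\subset[0,1]^k\times[0,1]^n$ be tame and let $0\le d<n$. One of the following holds.
\begin{itemize}
\item[(a)] There is a regular tame map $\sigma$ with Jacobian $\asymp1$ on a large cube in $\R^{d+1}\times\R^{n-d-1}$, such that each $\sigma(\cdot,v'')$ takes values in a single fiber $U_{p(v'')}$. The map $p(\cdot)$ is tame.
\item[(b)] There are $s_0\prec1$ and sets $E_1,E_2$ of measure at most $s_0$ such that, for $s_0\le s\le1$, the set $\{(p,u)\in U:p\notin E_1,\ u\notin E_2\}$ meets at most $s^{-k-d}\log(1/t)$ cubes of the grid of side $s$.
\end{itemize}
\end{lem}

\begin{proof}
Take $(p,u)\in U$ with each of $p$ and $u$ generic over $U$. Choose a maximal set $I$ of indices for which $(p,u_I)$ is generic. By Lemma \ref{tame}(v), the remaining coordinates of $u$ are within some $t^\delta$ of one of a tame number of graphs over $(p,u_I)$. If $|I|\le d$ for all such points, saturation and Lemma \ref{tame}(i) give (b).

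Suppose instead that $|I|>d$ at some point. By definable choice, select a tame section $\sigma(p,u_I)\in U_p$ within $t^\delta$ of the relevant graph, with $\sigma_I=u_I$. The index of the graph takes a tame number of values, so it does not affect genericity. At our point $\sigma-u\prec1$, so the value of $\sigma$ is generic. Thus $\sigma$ is a regular submersion by Lemma \ref{tame}(iv). Freeze all but $n-|I|$ suitable coordinates of $p$ to get a map with Jacobian $\asymp1$. Taking $d+1$ of the variables $u_I$ as the first group gives (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We prove the following statement by induction on $d=0,\dots,n$. Put $k=n-d$ and $r=t^\e$, and let $\Pi_p$ be the slab
\[\Pi_p=\{(u',u'')\in(0,1)^d\times(0,1)^k:\ |u''-p|_\infty<r/2\}.\]

\noindent$(P_d)$ \emph{For every $\e$, every box contains a box $\psi$, defined on $(0,1)^n$, for which there are a definable family $W_b$ and a tame map $b(p)$ with $\psi(\Pi_p)\subset W_{b(p)}$ and $|W_{b(p)}|\le\mu/r$.}

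For $d=0$, restrict to a cube where $\psi$ is regular. Let $W_{b(p)}$ be the $t^3$-neighborhood of the image of $\Pi_p$ under a Taylor polynomial of $\psi$ at $p$, of sufficiently high standard degree. It lies in the $2t^3$-neighborhood of the box, so its measure is $\preceq\mu$.

Assume $(P_d)$ with $d<n$ and $\e$ small. We prove $(P_{d+1})$ with $C\e$ in place of $\e$, where $C$ depends only on $n$. Define
\[\cA f=t^{-2}\bigl(A(f\circ\psi^{-1})\bigr)\circ\psi.\]
This operator has $L^2$ norm $\preceq1$. Since the box is extremal, $\|\cA\one\|_1\succeq1$.

\emph{Step 1: the image of a slab lives on small definable sets.} Cover $W_{b(p)}$ up to measure $t^{10}$ by charts $\varphi_i$, as in Lemma \ref{tame}(ii), and put $L=2n+5$. Replace the indicator function of $\varphi_i^{-1}\psi(\Pi_p)$ by its average over cubes of side $r^L$. By Lemma \ref{tame}(i), this changes $\one_{\psi(\Pi_p)}$ by $\preceq r^{n+2}\mu^{1/2}$ in $L^2$. The Cauchy--Schwarz inequality then gives
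\[|\cA\one_{\Pi_p}|\preceq r^{-nL}\sum_i(h_i\circ\psi)^{1/2}+e_p,\qquad\|e_p\|_2\preceq r^{n+2},\]
where
\[h_i(x)=t^{-4}\int\bigl|A\one_{\varphi_i(c+[0,r^L]^n)}(x)\bigr|^2\,dc.\]
The function $h_i$ is constructible in $(b(p),x)$, of standard complexity, and $\int h_i\preceq\mu/r$. So the set $\{h_i\ge r^{2nL+2n+4}\}$ has measure at most $r^{-C}\mu$.

Pull these sets back by $\psi$ and apply Lemma \ref{tame}(vi) in the variables $(p,u)$. Up to measure $r^{2n+4}$ we obtain $\preceq1$ tame sets. The fibers of each are preimages under $\psi$ of members of a definable family, of measure at most $r^{-C}\mu$. Delete from each fiber the points within $r^{2n+4}$ of its complement. Call the resulting sets $U^j$, and their union $U$. Then
\begin{equation}\label{off}
\iint_{(p,u)\notin U}|\cA\one_{\Pi_p}(u)|\,du\,dp\preceq r^{n+2}.
\end{equation}
If some $U^j$ satisfies Lemma \ref{alt}(a), then $\psi\circ\sigma$, restricted and rescaled, satisfies $(P_{d+1})$. Indeed, $\sigma$ maps a slab of width $r^{2n+5}$ to within $r^{2n+4}$ of the image of its central leaf.

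\emph{Step 2: the other alternative contradicts minimality.} Suppose every $U^j$ satisfies (b). The family is internal, so one $s_0\prec1$ serves for all $j$. Choose $s\prec1$ with $s\ge\max(s_0,r^{1/2})$ and $1/s$ an integer. After we delete $\{p\in E_1\}$ and $\{u\in E_2\}$, where $|E_1|,|E_2|\prec1$, the set $U$ meets $\preceq s^{-n}$ grid cubes.

For a grid cube $q$ in the $p$-space, let $V_q$ be the union of the $u$-cubes that occur with it. Then $\sum|V_q|\preceq1$. Put
\[f_q=r^{-k}\int_{q\setminus E_1}\one_{\Pi_p}\,dp,\qquad Y_q=(0,1)^d\times q.\]
We have $\sum\|f_q-\one_{Y_q}\|_2^2\le C(|E_1|+r/s)\prec1$, and likewise $\|\one-\sum f_q\|_2\prec1$. Since $k\ge1$, \eqref{Min} gives $\|\cA\one_{Y_q}\|_2^2\prec s^k$. Hence $\sum\|\cA f_q\|_2^2\prec1$. By \eqref{off}, up to an error $\prec1$,
\[\|\cA\one\|_1\le\sum_q\int_{V_q}|\cA f_q|\le\Bigl(\sum|V_q|\Bigr)^{1/2}\Bigl(\sum\|\cA f_q\|_2^2\Bigr)^{1/2}\prec1.\]
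This contradiction completes the induction.

Applying $(P_n)$ with $\e=1,\frac12,\frac13,\dots$ gives a decreasing sequence of boxes. Their preimages under the first box contain large cubes. By saturation one large cube lies in all of these preimages, and its image is tight.
\end{proof}

\section{The rank calculation}\label{rank}

This section proves Proposition \ref{P2}. Suppose the largest rank of a tight box is $m<n$, and put $l=n-m$. We shall show that $A$ acts like a polynomial in one of the $l$ missing directions, over a distance much longer than the box. We can then spread out a test function in that direction and exceed the norm of $A$.

\subsection{Coordinates}
Take a tight box $\psi$ of rank $m$, with its map $a$. For each $\e=1/j$, cover a definable superset of measure at most $t^{-\e}\mu$ by charts. After shrinking, the box lies in the image of a single chart for each $j$.

If $\kappa$ is the inverse of that chart, then $\kappa\circ\psi$ is regular near a generic point, with Jacobian $\succeq t^\e$. Expanding $da_1\wedge\dots\wedge da_m$ in the forms $d\kappa_I$ gives a coefficient $\succeq1$. The complementary components $\theta=(\theta_1,\dots,\theta_l)$ of $\kappa$ therefore satisfy
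\begin{equation}\label{jac}
\det D(a,\theta)\succeq t^\e/\mu
\end{equation}
at the image of that point. Note that $\theta$ depends on $\e$ but $a$ does not.

Let $\kk$ be a countable definably closed field containing $t$ and the parameters of $T$ and of all these definable sets and maps. Take the point above to be generic over $\kk$ and $\psi$. Let $\hX$ be the set of all points having the same type as its image.

The set $\hX$ contains a box, every box in it is tight, and all points of $a(\hX)$ are free. On $\hX$ each $(a,\theta)$ satisfies \eqref{jac} and is injective with values in $[0,1]^n$. Letting $\e\to0$, we get
\begin{equation}\label{vol}
|Y|\preceq\mu\,|a(Y)|\quad\text{for tame }Y\subset\hX.
\end{equation}

For the same reason $a\circ\psi$ is a regular submersion near the generic points of \emph{any} box $\psi$ in $\hX$. By shrinking and reparametrizing we can \emph{normalize} such a box. This means that $u=(u',u'')$ with $a(\psi(u))=u'$, and that $G\circ\psi$ satisfies the conclusion of Lemma \ref{tame}(iii) for every $\kk$-definable $G$. For any definable $G$, with arbitrary parameters,
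\begin{equation}\label{flat}
\nabla_{u''}(G\circ\psi)\prec G\circ\psi\quad\text{at points generic over $G$ and $\psi$}.
\end{equation}
Otherwise we could append a multiple of $G$ to $a$ and obtain rank $m+1$.

Fix a normalized box and a choice of $\theta$. Let $r_j$ be the largest derivative of $\theta_j\circ\psi$ along a unit vector annihilating $u',\theta_1,\dots,\theta_{j-1}$. By shrinking we may assume, for all choices of $\theta$, that $r_j$ varies by a bounded factor, and we treat it as a constant. The Jacobian of $(a,\theta)\circ\psi$ is $\asymp r_1\cdots r_l$. We claim that for every $\delta$ there is a $\kk$-definable $c'$ with
\begin{equation}\label{center}
|\theta_j-c'(a,\theta_1,\dots,\theta_{j-1})|\le t^{-\delta}r_j\quad\text{on }\hX.
\end{equation}

Indeed, by tightness $(a,\theta)(\hX)$ lies in a $\kk$-definable set of measure at most $t^{-\delta}r_1\cdots r_l$. We may take this set to be a cell whose $n$ successive heights are constant up to a factor $t^{-\delta}$. Apply Lemma \ref{tame}(iii) to the difference between a coordinate and its lower wall. This shows that the heights are $\succeq1,\dots,1,r_1,\dots,r_l$ respectively. Comparing volumes, none exceeds its lower bound by more than $t^{-C\delta}$. This proves \eqref{center}.

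\subsection{The support of the interaction}
Call a pair of tame sets $X,Y\subset\hX$ \emph{essential} if $\langle A\one_Y,\one_X\rangle\succeq t^2\mu$. Let $Z$ be the set of $z\in a(\hX)^2$ such that every large cube centered at $z$ contains $a(X)\times a(Y)$ for some essential pair. Then
\begin{equation}\label{meets}
Z\cap\bigl(a(X)\times a(Y)\bigr)\ne\emptyset\quad\text{for every essential pair.}
\end{equation}
To see this, bisect $[0,1]^{2m}$ repeatedly, down to side about $t$. At each stage keep a subcube carrying at least $4^{-m}$ of the pairing. Any point of $a(X)\times a(Y)$ in the last cube lies in $Z$.

Choose $z\in Z$ having a free subtuple $\zeta_0$ of the greatest possible length $e$. Reorder the $2m$ coordinates as $(\zeta,\eta)$, so that $z=(\zeta_0,\eta_0)$. By Lemma \ref{tame}(v) there is a $\kk$-definable $\sigma$ with $\eta_0-\sigma(\zeta_0)\prec1$. Put $w=\eta-\sigma(\zeta)$.

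Take a large cube $B$ about $z$ so small that the following hold on it. The type of $\zeta$ is constant. Every $\kk$-definable $G(\zeta)$ satisfies Lemma \ref{tame}(iii). Finally, $|w|<|G(\zeta_0)|/4$ whenever $G(\zeta_0)\succeq1$. At a point of $Z\cap B$, the maximality of $e$ gives $w_i-G(\zeta)\prec1$ for some $G$, and the last condition then forces $G(\zeta_0)\prec1$. Therefore
\begin{equation}\label{supp}
w\prec1\quad\text{on }Z\cap B.
\end{equation}

Write the graph $w=0$, in the original order of coordinates, as $\zeta\mapsto(\pi_1\zeta,\pi_2\zeta)$. Both $\pi_i$ are regular submersions by Lemma \ref{tame}(iv). Choose regular $\kk$-definable frames for $\ker d\pi_1$ and $\ker d\pi_2$, each with a maximal minor equal to $1$.

\begin{lem}\label{bracket}
Some $e$ iterated brackets of these vector fields have determinant $\asymp1$ throughout $B$.
\end{lem}

\begin{proof}
All minors formed from brackets are $\kk$-definable, so their sizes are constant on $B$. Suppose the largest minor that is $\asymp1$ has order less than $e$. Then every bracket is a regular combination of those in this minor, up to an error $\prec1$. By Gronwall's inequality their flows preserve their span up to an error $\prec1$.

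Compose these flows, starting from a transversal, as in the proof of Frobenius' theorem. A transversal coordinate $\phi$ is regular, has $\nabla\phi\asymp1$, and has derivatives $\prec1$ along both families of fibers. Thus $\phi-\phi_i\circ\pi_i\prec1$ for regular functions $\phi_1,\phi_2$ with gradients $\asymp1$. After shrinking $B$, saturation lets us replace $\phi_i$ by a Taylor polynomial of tame degree. By \eqref{supp},
\begin{equation}\label{link}
\phi_1(z_1)-\phi_2(z_2)\prec1\quad\text{for }(z_1,z_2)\in Z\cap B.
\end{equation}

Take an essential pair over $B$. Let $X_i$ be the part of $X$ where $\phi_1\circ a\in[is,(i+1)s)$, and define $Y_j$ in the same way using $\phi_2$. These sets have measure $\preceq s\mu$ by \eqref{vol}. For every $s=t^\e$, \eqref{Min} gives
\[\sum_{|i-j|\le1}|\langle A\one_{Y_j},\one_{X_i}\rangle|\prec t^2\mu.\]
By saturation, this sum is less than $\frac12|\langle A\one_Y,\one_X\rangle|$ for some $s\asymp1$. So some pair $X_i,Y_j$ with $|i-j|>1$ is essential. This contradicts \eqref{meets} and \eqref{link}.
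\end{proof}

\subsection{Definable functions of pairs}
Take an essential pair $X,Y$ over $B$. By Lemma \ref{box}, $X$ contains a normalized box $\psi_1$ on which $A\one_Y$ has constant sign and is $\succeq t^2$. Choose $g$ so that $g\circ\psi_1$ is a regular tame bump with values in $[0,1]$ and integral $\asymp1$, supported in the middle half of the cube. A rescaling of $\prod(1-u_i^2)_+^D$, with $D$ infinite and tame, will do. Applying Lemma \ref{box} to $g$ and $Y$ gives a normalized box $\psi_2$ in $Y$ and a similar bump $f$, with
\begin{equation}\label{fg}
\langle Af,g\rangle\succeq t^2\mu.
\end{equation}

Let $S$ be the set of $(\zeta,u'',v'')$ for which $u=(\pi_1\zeta,u'')$ and $v=(\pi_2\zeta,v'')$ lie in the domains of $\psi_1$ and $\psi_2$. Write $x=\psi_1(u)$ and $y=\psi_2(v)$. Some superlevel sets of $g$ and $f$ form an essential pair. So $S$ contains a large cube, by \eqref{meets} and \eqref{supp}. The next lemma extends \eqref{flat} to functions of pairs.

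\begin{lem}\label{pairs}
Let $h$ be definable, and suppose that $H=h(\zeta,\theta(x),\theta(y))$ is regular on a large cube in $S$. Then $\nabla_{u''}H\prec1$ and $\nabla_{v''}H\prec1$ there.
\end{lem}

\begin{proof}
By symmetry it suffices to treat $P=\nabla_{u''}H$. Suppose that $\partial H/\partial u''_i\asymp1$ on a large cube. We work inside this cube. A hat denotes the formal Taylor series at a point, and $\equiv0$ means that every coefficient is $\prec1$.

\emph{Step 1.} Use $u$ and complementary variables $\omega$ as regular coordinates. Let $\nu$ be a vector of formal series in the increments of $u$ alone, with coefficients $\preceq1$. We claim that, after shrinking, the condition $\widehat P\cdot\nu\equiv0$ at $(u,\omega)$ does not depend on $\omega$.

Choose a point and derivatives $\partial_\omega^{I_1}P,\dots,\partial_\omega^{I_q}P$ having a $q\times q$ minor $\asymp1$, with $q$ as large as possible. Near that point, row-reduce them to vectors $P_1,\dots,P_q$ that form the identity in the columns of this minor. Every $\partial_\omega^IP$ is a regular combination of the $P_j$ up to an error $\prec1$. Hence so is each first derivative $\partial_\omega P_j$. That derivative vanishes in the distinguished columns, so it is $\prec1$. Differentiating in $\omega$ shows that $\widehat P\cdot\nu\equiv0$ if and only if $\widehat P_j\cdot\nu\equiv0$ for all $j$. This proves the claim. Shrink again to get the same property for $P'=\nabla_{v''}H$ and $v$.

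\emph{Step 2.} Fix a point $s_0$ in the cube. Let $\kk'$ be the definable closure of $\kk$, the parameters of $h$, and the Taylor coefficients of $\psi_2$ at $v(s_0)$. Consider finite chains $s_0,\dots,s_N$ in the cube in which consecutive points share either $u$ or $v$. By Lemma \ref{bracket}, the vector fields tangent to the fibers of $u$ and of $v$ have brackets with determinant $\asymp1$. The proof of Chow's theorem by commutators of flows uses finitely many derivatives and loses only powers of the constants. So the endpoints of such chains fill a large cube. Choose a chain with $u(s_N)$ generic over $\kk'$ and $\psi_1$.

By \eqref{flat}, $\partial/\partial u_i''$ defines a small derivation $\xi$ over $\kk'$ on the definable closure of $\kk'$ and $x(s_N)$. By Lemma \ref{ext}, extend it to a field containing every $s_j$ and the Taylor coefficients of $\psi_1$ and $\psi_2$ at the corresponding points. Let $\xi$ act on series coefficient by coefficient.

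\emph{Step 3.} At each $u=u(s_j)$ define the formal vector field
\[\nu_u=(D\widehat\psi_1)^{-1}\xi\widehat\psi_1=(\nu_u',\nu_u''),\]
and define $\nu_v$ in the same way. Let $\Gamma$ be the Taylor series of $(a,\theta)\circ\psi_1$, for any of our choices of $\theta$. The chain rule gives $\xi\Gamma=D\Gamma\cdot\nu_u$. The coefficients of $\Gamma$ and $\xi\Gamma$ are $\preceq1$, and $\det D\Gamma(0)\succeq t^\e$. So the coefficients of order $k$ in $\nu_u$ are $\preceq t^{-(k+1)\e}$. Since $\nu_u$ does not depend on $\e$, all its coefficients are $\preceq1$.

The first $m$ components of the same identity give $\nu_u'=\xi u'$. We also have $\xi\widehat\pi_1=D\widehat\pi_1\cdot\xi\zeta$, and similarly for $v$. Applying $\xi$ to the composite series $\widehat H$ at $s_j$ therefore gives
\[\xi\widehat H=\widehat{\nabla_\zeta H}\cdot\xi\zeta+\widehat P\cdot\nu_u''+\widehat{P'}\cdot\nu_v''.\]
Since $\xi$ is small, $\xi\widehat H\equiv0$ and $\xi\zeta\prec1$. So at each $s_j$ the conditions $\widehat P\cdot\nu_u''\equiv0$ and $\widehat{P'}\cdot\nu_v''\equiv0$ are equivalent.

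They hold at $s_0$, where $\nu_v=0$. By Step 1 they pass along the chain to $s_N$. There the constant term of $\nu_u$ is $\partial/\partial u_i''$. Hence $\partial H/\partial u_i''\prec1$, a contradiction.
\end{proof}

Lemma \ref{pairs} applies near generic points, but the kernel might be concentrated near other points of $S$. The next lemma covers all of them. Order the variables as
\[\zeta,\ \theta_1(y),\dots,\theta_l(y),\ \theta_1(x),\dots,\theta_l(x).\]

\begin{lem}\label{far}
Let $\vartheta$ be one of the last $2l$ variables, and let $r$ be the corresponding number $r_j$. If $c$ is a $\kk$-definable function of the preceding variables, then $\vartheta-c\succ r$ throughout $S$.
\end{lem}

\begin{proof}
We show at the same time, by induction, that the tuple of variables up to $\vartheta$ has constant type on $S$. This is true of $\zeta$.

At a generic point of $S$, apply Lemma \ref{tame}(iii) and Lemma \ref{pairs} to a multiple of $\vartheta-c$, in the direction that defines $r$. This gives $|\vartheta-c|\ge t^{-3\delta}r$ at that point, for some $\delta$. Take $c'$ as in \eqref{center}, so that $|\vartheta-c'|\le t^{-\delta}r$ on $S$. By the induction hypothesis, $c'-c$ has constant sign and modulus at least $t^{-2\delta}r$ on $S$. Hence $\vartheta-c$ has constant sign and is $\succ r$ on $S$. By o-minimality these signs determine the type.
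\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{P2}}
Let $\chi$ be a piecewise polynomial cutoff of class $C^{2m+2}$, equal to $1$ for $|w|\le\frac12$ and to $0$ for $|w|\ge1$. Let $A_s$ have kernel $A(x,y)\chi(w/s)$, with $w$ evaluated at $(a(x),a(y))$. If $e=2m$ there are no variables $w$, and $A_s=A$.

Fix a small rational $\e$ and put $s=t^\e$. Choose $\theta$ so that \eqref{jac} holds with exponent $\e/4$. We use $(a,\theta)$ as coordinates on a $\kk$-definable set $W_0\supset\hX$ on which this map is injective and has Jacobian at least $t$. In these coordinates, the derivatives of order $k$ of $f$ and $g$ are $\preceq t^{-k\e/2}$.

Let $\tilde A$ be the kernel of $A$ in the variables $(\zeta,w,\theta(x),\theta(y))$, including the Jacobian factors and extended by zero outside the image of $W_0\times W_0$. Fix a standard $k>40/\e$. For $|I|<k$ form the moments
\[M_I(\zeta,\theta(y),\theta(x))=\frac1{I!}\int\tilde A\,\chi(w/s)\,w^I\,dw.\]
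These are constructible functions of standard complexity, with parameters in $\kk$, and they are $\preceq t^{-2}$. Let $r_l$ refer to the box $\psi_1$. By Lemmas \ref{bern} and \ref{far} there is one $\delta$ such that, for \emph{every} standard $j$,
\begin{equation}\label{cauchy}
\partial_{\theta_l(x)}^jM_I\preceq t^{-2}(t^{-\delta}r_l)^{-j}
\end{equation}
on $S$, and within distance $t^{-\delta}r_l$ of $S$ in the direction of $\theta_l(x)$.

Let $\varphi$ be a standard step function on $[-1,1]$ with integral $1$ and vanishing moments of orders $1,\dots,D-1$. Put $R=t^{-\delta'}r_l$, where $0<\delta'\le\delta/2$. Let $\tilde g$ be the convolution of $g$ with $R^{-1}\varphi(\cdot/R)$ in the variable $\theta_l$. It has three properties.

First, given a $\kk$-definable $W$ with $\hX\subset W\subset W_0$, the function $\tilde g$ is supported in $W$ if $\delta'$ is small. Indeed, by Lemma \ref{far} the walls of $W$ are at distance $\succ r_l$ in the direction of $\theta_l$. This is a property of the type of $x$, so it holds on all of $\hX$. For the same reason, \eqref{logder} shows that the Jacobian of $(a,\theta)$ changes by a bounded factor along the segments of length $R$.

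Second, $\tilde g$ is small. The level curves of $(a,\theta_1,\dots,\theta_{l-1})\circ\psi_1$ are tame, so they have length $\preceq1$. Along them $\theta_l$ moves with speed $\asymp r_l$. Thus $\tilde g\preceq r_l/R\prec1$. Since also $\|\tilde g\|_1\preceq\mu$, we have $\|\tilde g\|_2\prec\mu^{1/2}$, and so
\begin{equation}\label{small}
\langle Af,\tilde g\rangle\prec t^2\mu.
\end{equation}

Third, $A_s$ does not distinguish $g$ from $\tilde g$. In $\langle A_sf,g-\tilde g\rangle$, expand $(g-\tilde g)(x)f(y)$ in powers of $w$ to order $k$. The remainder contributes $\preceq t^{-2}(st^{-\e/2})^k\le t^{18}$. In each remaining term, move the convolution onto $M_I$. What is left is the integral over $S$ of $\partial_w^I(g\otimes f)|_{w=0}$ against the difference between $M_I$ and its average. By \eqref{cauchy} and Taylor's theorem, this difference is $\preceq t^{-2+D\delta/2}$. Since $\delta$ does not depend on $D$, we can take $D$ so large that
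\begin{equation}\label{same}
\langle A_sf,g-\tilde g\rangle\preceq t^{18}\prec t^2\mu.
\end{equation}

Put $g^*=g-\tilde g$. It is tame constructible, bounded by $2$, and supported in $W\cap a^{-1}(a(X))$. By \eqref{fg}, \eqref{small} and \eqref{same},
\begin{equation}\label{last}
|\langle(A-A_s)f,g^*\rangle|\ge\tfrac12|\langle Af,g\rangle|.
\end{equation}
We have achieved this for every small $\e$ and every $W$, with the same $f$ and $g$. By saturation, \eqref{last} holds for some $s\asymp1$ and some tame constructible $g^*$ that is bounded by $2$ and supported in $\hX\cap a^{-1}(a(X))$.

Partition $B$ into $\preceq1$ large cubes, on each of which either $1-\chi(w/s)$ vanishes or $|w|\ge s/4$. One cube of the second kind contributes $\succeq t^2\mu$ to \eqref{last}. On it, expand a smooth extension of $1-\chi(w/s)$ in a Fourier series. Its $C^{2m+2}$ norm is $\preceq1$, so a single term, of frequency $\preceq1$, contributes $\succeq t^2\mu$.

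This term is a function of $a(x)$ times a function of $a(y)$. Approximate the two factors by step functions, pass to superlevel sets of $f$ and $\pm g^*$, and apply Lemma \ref{tame}(vi). We obtain an essential pair over $B$ on which $|w|\ge s/4\succeq1$. This contradicts \eqref{meets} and \eqref{supp}. Hence $m=n$. \qed

\section{Further remarks}

\subsection{Radon transforms}
Let $\mathcal M\subset\R^d\times\R^d$ be a real-analytic submanifold, of any codimension, whose two projections are submersions. Let $\mathcal R_\Psi$ be the operator whose kernel is $\Psi$ times surface measure on $\mathcal M$. Consider the supremum of those $\delta$ for which $\mathcal R_\Psi:L^2\to H^\delta$ for all $\Psi$ supported near a given point. This supremum is rational or infinite.

Indeed, let $w$ be a sufficiently high power of the Laplacian applied to a sufficiently smooth piecewise polynomial bump. Convolve the surface measure, restricted to a small cube, with $w(\cdot/\tau)$ in $x$. This gives a bounded constructible kernel. Restrict it to the cube of side $r$ about the point. By the description of Sobolev and Besov spaces through local means, the exponent in Proposition \ref{rat} is $d$ plus the supremum in question, when the latter is finite.

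\subsection{The endpoint}
The $\e$ in Theorem \ref{B} cannot be removed in general. For $\Phi=x_1x_2y$ the sharp bound is $\lambda^{-1/2}(\log\lambda)^{1/2}$; see \cite{T,X}. Our argument does not show that the loss is always logarithmic, and it does not decide the case $\alpha=\gamma\beta$ of Theorem \ref{A}. Since it relies on compactness, it also gives no formula for $\gamma$ and no bound on its denominator.

\begin{thebibliography}{99}
\bibitem{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Algebraicity of holomorphic mappings between real algebraic sets in $\mathbf C^n$}, Acta Math. 177 (1996).
\bibitem{BGZZ} S. Basu, S. Guo, R. Zhang and P. Zorin-Kranich, \emph{A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.
\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).
\bibitem{CLY} C. Cho, J. B. Lee and C. W. Yang, \emph{Sharp $L^2$ estimates for $(2+1)$-dimensional oscillatory integral operators with homogeneous binomial phases}, arXiv:2608.08683.
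\bibitem{Choi} W. Choi, \emph{$L^2$ and $H^p$ boundedness of strongly singular operators and oscillating operators on Heisenberg groups}, arXiv:1205.1185.
\bibitem{Chr} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998).
\bibitem{CM} R. Cluckers and D. J. Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011).
\bibitem{vdD} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem{F} C. Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. 124 (1970).
\bibitem{GPT} A. Greenleaf, M. Pramanik and W. Tang, \emph{Oscillatory integral operators with homogeneous polynomial phases in several variables}, J. Funct. Anal. 244 (2007).
\bibitem{GS} A. Greenleaf and A. Seeger, \emph{Oscillatory and Fourier integral operators with degenerate canonical relations}, Publ. Mat., extra volume (2002).
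\bibitem{H} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).
\bibitem{I} A. W. Ingleton, \emph{The Hahn--Banach theorem for non-Archimedean valued fields}, Proc. Cambridge Philos. Soc. 48 (1952).
\bibitem{KP} E. Kaplan and N. Pynn-Coates, \emph{Monotone $T$-convex $T$-differential fields}, arXiv:2309.13951.
\bibitem{LL} N. Laghi and N. Lyall, \emph{Strongly singular integral operators associated to different quasi-norms on the Heisenberg group}, arXiv:math/0610909.
\bibitem{LT} J. Lang and W. Tang, \emph{Decay rates for $(2+1)$-dimensional oscillatory integral operators with homogeneous polynomial phases}, arXiv:2608.06178.
\bibitem{LR} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997).
\bibitem{L} N. Lyall, \emph{Strongly singular convolution operators on the Heisenberg group}, Trans. Amer. Math. Soc. 359 (2007).
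\bibitem{M} B. Malgrange, \emph{Int\'egrales asymptotiques et monodromie}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem{PS} D. H. Phong and E. M. Stein, \emph{The Newton polyhedron and oscillatory integral operators}, Acta Math. 179 (1997).
\bibitem{T} W. Tang, \emph{Decay rates of oscillatory integral operators in ``$1+2$'' dimensions}, Forum Math. 18 (2006).
\bibitem{W} S. M. Webster, \emph{On the mapping problem for algebraic real hypersurfaces}, Invent. Math. 43 (1977).
\bibitem{X} S. Xu, \emph{Sharp decay estimates for $(2+1)$-dimensional oscillatory integral operators via Newton height}, arXiv:2607.16185.
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}
\end{document}
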